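# The Dirichlet problem for the Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ricci flow on a compact manifold with boundary when the induced boundary metric is prescribed. This problem fails the complementing condition. We prove that it is nevertheless well posed if the Brown–York tensor of the boundary is positive definite, and ill posed if that tensor has a negative eigenvalue. If the boundary is allowed to move by mean curvature, no convexity is needed: from every initial metric we construct such a Ricci flow, with fixed boundary metric, as the gradient flow of Perelman's $\lambda$-functional. Near any strictly stable critical point, in particular near any convex Euclidean domain, this flow exists for all time and converges exponentially.

## 1. Introduction

Let $M$ be a compact connected manifold of dimension $n+1\ge3$ with boundary $\Sigma\neq\emptyset$. For a metric $g$, let $g^T$ be the induced metric, $\nu$ the outward unit normal, $A=\nabla\nu$ the second fundamental form, and $H=\operatorname{tr}A$. The *Brown–York tensor* is
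$$\Pi=Hg^T-A .$$
It is positive definite when every sum of $n-1$ principal curvatures is positive. In dimension three this means strict convexity.

### Previous results

Short-time existence for the Ricci flow on $M$ was proved by Shen [Sh] for umbilic boundaries and by Pulemotov [Pu1] for boundaries of constant mean curvature. Gianniotis [G] treated arbitrary initial metrics by prescribing $H$ and the conformal class of $g^T$. Chow [Ch] also treated arbitrary initial metrics, by doubling. His flow preserves curvature conditions under convexity assumptions, but makes the boundary instantly totally geodesic. Two basic problems remained.

*The Dirichlet problem.* Headrick and Wiseman [HW] proposed prescribing $g^T$, and studied symmetric solutions numerically. Anderson [An] showed that this condition is not elliptic for the Einstein equations, which led to the conditions used in [G]. Convexity is known to improve the Dirichlet problem for the Einstein equations; see Witten [W] and, for a Lorentzian well-posedness theorem, An and Anderson [AA]. For the Ricci flow, I know of no well-posedness theorem for this problem in dimension at least three without symmetry.

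*Perelman's gradient structure* [P]. Following Ecker [E], Lott [Lo] introduced the appropriate functional on a manifold with boundary. Its time derivative contains a boundary term with no sign in general. Pulemotov [Pu2] studied monotonicity in cohomogeneity one. Jouttijärvi [J] proved short-time existence under boundary conditions for which the first variation of $\lambda$ has no boundary term. These works do not construct the gradient flow. The convergence theorems I know of in dimension at least three assume an umbilic boundary or symmetry [Sh, Co, Ch, Li].

### Results

All data are smooth. Fix $p>n+3$. A smooth flow $g(t)$, $0<t\le T$, *starts at* $g_0$ if there are diffeomorphisms $\phi_t$, smooth in $t>0$ and fixing $\Sigma$ pointwise, such that $\phi_t^*g(t)$ lies in $W^{2,1}_p(M\times(0,T))$ and has initial value $g_0$. In particular $\phi_t^*g(t)\to g_0$ in $C^{1,\alpha}$, as in [G].

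The data are *compatible* if some smooth family of metrics satisfies the initial and boundary conditions and solves the evolution equation to infinite order at $t=0$. This is necessary for smoothness at $t=0$. By Borel's lemma it amounts to the usual corner conditions.

**Theorem A.** *Let $g_0$ be a metric with $\Pi>0$, and let $\gamma(t)$ be a family of metrics on $\Sigma$ with $\gamma(0)=g_0^T$. Consider*
$$\partial_tg=-2\operatorname{Ric},\qquad g(t)^T=\gamma(t).\tag{1.1}$$

1. *For some $T>0$ there is a smooth solution on $M\times(0,T]$ starting at $g_0$. In DeTurck gauge it is the unique $W^{2,1}_p$ solution.*
2. *For compatible data there is a smooth solution $g$ on $M\times[0,T]$ with $g(0)=g_0$. Two smooth solutions with the same data agree as long as one of them has $\Pi>0$.*
3. *For $g$ as in (2) there are $C,\delta>0$ with the following property. If $\tilde g$ is a smooth Ricci flow on $M\times[0,T']$ with $T'\le\delta$, $\tilde g(0)=g_0$ and $\|\tilde g^T-g^T\|_{C^4}\le\delta$, then*
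$$\sup|\tilde H-H|\le C\|\tilde g^T-g^T\|_{C^4(\Sigma\times[0,T'])}.$$

If $\Pi$ has a negative direction, the estimate in (3) fails, even with an arbitrary loss of derivatives.

**Theorem B.** *Let $g$ be a smooth Ricci flow on $M\times[0,T]$ such that $\Pi$ has a negative eigenvalue somewhere at $t=0$. For every $k\in\mathbb N$ and $\delta>0$ there is a smooth Ricci flow $\tilde g$ on $M\times[0,T']$, for some $T'\le\delta$, with $\tilde g(0)=g(0)$, $\|\tilde g-g\|_{C^k}\le\delta$ and*
$$\|\tilde g^T-g^T\|_{C^k(\Sigma\times[0,T'])}<\delta\sup|\tilde H-H|.$$

Next fix $\eta\in C^\infty(\Sigma)$, for example $\eta=0$, and put
$$\lambda(g)=\inf\Big\{\int_M(R+|\nabla f|^2)e^{-f}d\mu+2\int_\Sigma(H-\eta)e^{-f}dA\ :\ \int_Me^{-f}d\mu=1\Big\}.$$
This is the lowest eigenvalue of $-4\Delta+R$ under the condition $2\partial_\nu w+(H-\eta)w=0$. The minimizer $f=f(g)$ is unique, $w=e^{-f/2}$ is the ground state, and
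$$2\Delta f-|\nabla f|^2+R=\lambda,\qquad \partial_\nu f=H-\eta.\tag{1.2}$$

**Theorem C.** *For every metric $g_0$ and every $\eta$, the problem*
$$\partial_tg=-2\big(\operatorname{Ric}+\nabla^2f(g)\big),\qquad g(t)^T=g_0^T\tag{1.3}$$
*has a smooth solution on some $M\times(0,T]$ starting at $g_0$. It is unique in DeTurck gauge. For compatible data it is smooth up to $t=0$. Smooth solutions are determined by their initial values. Moreover $\lambda(g(t))\to\lambda(g_0)$ as $t\to0$, and*
$$\frac{d\lambda}{dt}=2\int_M|\operatorname{Ric}+\nabla^2f|^2e^{-f}d\mu .\tag{1.4}$$

A solution of (1.3) is a Ricci flow with respect to the time direction $\partial_t+\nabla f$. By (1.2), the boundary has outward velocity $\eta-H$ relative to that direction. For $\eta=0$ it therefore moves by mean curvature, as in [E, Lo].

By (1.4), if $R\ge c$ and $H\ge\eta$ initially, then the weighted scalar curvature $R+2\Delta f-|\nabla f|^2$ stays at least $c$. The boundary metric and the weighted mean curvature $H-\partial_\nu f=\eta$ stay fixed.

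The stationary points $g_*$ of (1.3) are steady solitons. Let $S$ be the linearization of $\operatorname{Ric}+\nabla^2f(g)$ at $g_*$. Call $g_*$ *strictly stable* if $\int\langle Sh,h\rangle e^{-f}d\mu>0$ for all nonzero $h\in W^{2,p}$ with $h^T=0$ and $\operatorname{div}(e^{-f}h)=0$. This says that the Hessian of $\lambda$ is negative transversally to diffeomorphisms.

**Theorem D.** *Let $g_*$ be strictly stable. If $g_0$ is $C^4$-close to $g_*$ and $g_0^T=g_*^T$, then the solution of (1.3) exists for all time. It converges exponentially in $C^\infty$ to $\psi^*g_*$, for a diffeomorphism $\psi$ fixing $\Sigma$. Every smooth compact convex domain in $\mathbb R^{n+1}$, with $\eta$ its mean curvature, is strictly stable.*

The idea behind Theorems A and B is as follows. The Gauss equation, which is the obstruction to ellipticity in [An], becomes under the flow an evolution equation on $\Sigma$ for the normal component of the metric. Its symbol is
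$$s+\frac{2\Pi(\zeta,\zeta)}{\sqrt{s+|\zeta|^2}},$$
where $s$ is dual to time. The second term has lower parabolic order, yet its sign decides well-posedness. In Theorem C the nonlocal term $\nabla^2f$ removes the degeneracy.

We do not treat the borderline case in which $\Pi\ge0$ has a kernel, and we make no claim about noncollapsing at the boundary.

## 2. Preliminaries

We identify vectors and one-forms using $g$. Write $\widehat v=v-\frac12(\operatorname{tr}v)g$ and $\beta(v)=\operatorname{div}\widehat v$. Then $\beta(\operatorname{Ric})=0$ and $\beta(\mathcal L_Xg)=\Delta X+\operatorname{Ric}(X)$. A prime denotes linearization. For a variation $h$, put $u=h(\nu,\cdot)^T$. We use the standard formulas
$$\begin{aligned}
-2\operatorname{Ric}'(h)&=\Delta_Lh-\mathcal L_{\beta(h)}g,\\
R'(h)&=\operatorname{div}\operatorname{div}h-\Delta\operatorname{tr}h-\langle\operatorname{Ric},h\rangle,\\
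2H'(h)&=\partial_\nu\operatorname{tr}h-(\operatorname{div}h)(\nu)-\operatorname{div}_\Sigma u-\langle A,h^T\rangle,\\
A'(h)&=\tfrac12(\nabla_\nu h)^T-\operatorname{sym}\nabla^\Sigma u+\text{terms of order }0 .
\end{aligned}\tag{2.1}$$

A *reference* is a smooth family $\bar g(t)$ satisfying the initial and boundary conditions. For compatible data we choose it to solve the equation to infinite order at $t=0$. The DeTurck field is $W^k=g^{ij}(\Gamma^k_{ij}-\bar\Gamma^k_{ij})$.

The model half-space is $\{(x,y):x\le0,\ y\in\mathbb R^n\}$. Indices $a,b$ are tangential.

### Function spaces

Let $T\le1$. We use spaces of sections defined for $-\infty<t\le T$ and vanishing for $t\le0$:
$$\mathbb E=W^{2,1}_p\ \text{ on }M,\qquad \mathbb F^j=W_p^{\,j-1/p,\,(j-1/p)/2}\ \text{ on }\Sigma\quad(j=1,2).$$
The norm of a fixed section is continuous in $T$ and tends to $0$ with $T$. Reflection at $t=T$ is a uniformly bounded extension operator. The following standard facts hold on $M$ and on the half-space, with $\theta>0$ and constants independent of $T$ ([LSU, Chapters II and IV]; see also [G, §2]).

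* **(F1)** The traces $h|_\Sigma\in\mathbb F^2$ and $\nabla h|_\Sigma\in\mathbb F^1$ are bounded by $C\|h\|_{\mathbb E}$. The $L_p$ and $L_\infty$ norms of $h$ and $\nabla h$, and the $\mathbb F^1$ norm of $h|_\Sigma$, are at most $CT^\theta\|h\|_{\mathbb E}$.
* **(F2)** These spaces are Banach algebras. Multiplication by a smooth function $c$ with bounded derivatives has norm at most $C\sup|c|+C_cT^\theta$.
* **(F3)** On the half-space, the scalar heat equation with source in $L_p$ and either Dirichlet data in $\mathbb F^2$ or Neumann data in $\mathbb F^1$ has a unique solution in $\mathbb E$, bounded by the data. The same holds on $\mathbb R^{n+1}$ without boundary data.

Let $\zeta$ be the Fourier variable for $y$, let $s=1+i\tau$ be the Laplace variable for $t$, and put $\sigma=\sqrt{s+|\zeta|^2}$. Call a symbol *admissible* if it is bounded and holomorphic in $\operatorname{Re}s\ge1$, and remains bounded on $\operatorname{Re}s=1$ under every product of the operators $\tau\partial_\tau$ and $\zeta_a\partial_{\zeta_a}$.

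By the Marcinkiewicz theorem [St, Chapter IV], an admissible symbol acts on $e^tL_p(\mathbb R^n\times\mathbb R)$. The operator commutes with translations, and it is causal by the Paley–Wiener theorem. Hence it acts on $\mathbb F^1$, uniformly in $T$.

**Lemma 1.** *Let $L$ be a linear operator between spaces of the above kind. Let $\sum\psi_j^2=1$ be a finite partition of unity supported in charts. Suppose there are operators $L_j$ on the model spaces, with inverses bounded uniformly for small $T$, such that $L\psi_j-\psi_jL_j$ and $\psi_jL-L_j\psi_j$ have norm $O(T^\theta)$. Then $L$ is uniformly invertible for small $T$.*

*Proof.* The operator $\sum\psi_jL_j^{-1}\psi_j$ is a left and right inverse up to $O(T^\theta)$. ∎

### The nonlinear step

Both flows will be written as $\mathcal N(z)=0$, where $z\in\mathbb X$ consists of $h=g-\bar g\in\mathbb E$ and possibly auxiliary unknowns.

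For regularity we use Angenent's parameter trick [Ang]. Given vector fields $X_1,\dots,X_k$ on $M$ tangent to $\Sigma$, put $\vartheta=\tanh t$. For small $b\in\mathbb R^{k+1}$ define
$$\Theta_b(\cdot,t)=\big(\exp(b_1\vartheta X_1)\circ\dots\circ\exp(b_k\vartheta X_k)(\cdot),\ t+b_0\vartheta\big).$$
Pulling back by $\Theta_b$ changes the smooth auxiliary data. It also replaces $\partial_t$ by $c_b(t)\partial_t+\mathcal L_{X_b(t)}$, with $X_b$ tangent to $\Sigma$. We will have the following properties.

* **(N1)** $\mathcal N$ is smooth on a ball in $\mathbb X$ and commutes with restriction to shorter time intervals. The radius and a bound for $D^2\mathcal N$ are independent of $T$.
* **(N2)** $D\mathcal N(0)$ is uniformly invertible for small $T$.
* **(N3)** The pulled-back equations define a map $\mathcal N_b(z)$ between the same spaces, smooth in $(b,z)$.
* **(N4)** One equation has the form $\partial_tg-g^{ij}\bar\nabla_i\bar\nabla_jg=F(\cdot,t,g,\bar\nabla g)$ with $F$ smooth.

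**Lemma 2.** *Assume (N1)–(N4). If $\|\mathcal N(0)\|$ is small in terms of the constants in (N1) and (N2), there is a unique solution $z$, and $\|z\|\le C\|\mathcal N(0)\|$. The tensor $h$ is smooth on $M\times(0,T)$. If the norm of $\mathcal N(0)$ on $[0,t]$ is $O(t^N)$ for all $N$, then $h$ is smooth up to $t=0$.*

*Proof.* The map $z\mapsto z-D\mathcal N(0)^{-1}\mathcal N(z)$ is a contraction of a small fixed ball. This gives a solution in the ball of half the radius, the estimate on every subinterval $[0,t]$, and invertibility of $D\mathcal N(z)$. The norm on $[0,t]$ of any other solution is continuous in $t$ and starts at $0$. That solution equals $z$ while it lies in the ball, so it never leaves the ball.

Decrease $T$ slightly. The family $\Theta_b^*z$ is continuous in $b$ and solves $\mathcal N_b=0$. By the implicit function theorem it is smooth in $b$. Differentiating at $b=0$ gives
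$$\vartheta^{\,j+k}\mathcal L_{X_k}\cdots\mathcal L_{X_1}\partial_t^jh\in\mathbb E\qquad\text{for all }j,k.$$
By (F1), this controls every derivative of $h$ involving at most one normal differentiation. Solve (N4) for the second normal derivative and induct. It follows that $h$ is smooth for $t>0$, and each derivative is bounded by some power of $1/t$.

Under the last hypothesis, $\sup|h(t)|=O(t^N)$ for all $N$. Interpolation on $M\times[t/2,t]$ gives the same for every derivative. ∎

## 3. Proof of Theorem A

The problem in DeTurck gauge is to find $g\in\bar g+\mathbb E$ with
$$E(g):=\partial_tg+2\operatorname{Ric}-\mathcal L_Wg=0,\qquad g^T=\gamma,\qquad W|_\Sigma=0.\tag{3.1}$$

### 3.1. An equivalent system

Near $\Sigma$, let $-x$ be the $g_0$-distance to $\Sigma$. On $\Sigma$ put $\ell(g)=-\log|dx|_g^2$, so that $\ell'(h)=h(\nu,\nu)$. Define
$$B=\operatorname{tr}_\gamma\partial_t\gamma+2(R_\gamma-H^2+|A|^2),\qquad
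Q^k=-(\partial_tg)^{ij}(\Gamma-\bar\Gamma)^k_{ij}-g^{ij}\partial_t\bar\Gamma^k_{ij}.$$
Every smooth family $g$ with $g^T=\gamma$ satisfies
$$(\partial_t-\Delta-\operatorname{Ric})W=Q+\beta(E)\quad\text{in }M,\tag{3.2}$$
$$\partial_t\ell-B=2\big(\widehat E+\widehat{\mathcal L_Wg}\big)(\nu,\nu)\quad\text{on }\Sigma.\tag{3.3}$$
Indeed, $\partial_tW=\beta(\partial_tg)+Q$, which gives (3.2). For (3.3), combine $2\,\widehat{\partial_tg}(\nu,\nu)=\partial_t\ell-\operatorname{tr}_\gamma\partial_t\gamma$ with the Gauss equation $2\,\widehat{\operatorname{Ric}}(\nu,\nu)=H^2-|A|^2-R_\gamma$.

If a vector field $V$ vanishes on $\Sigma$, then $\widehat{\mathcal L_Vg}(\nu,\nu)=\langle\nabla_\nu V,\nu\rangle$. We introduce unknowns $V$ and $\rho$, standing for $W$ and $\ell$, and drop the condition $\langle W,\nu\rangle=0$:
$$\begin{gathered}
E(g)=0,\qquad(\partial_t-\Delta-\operatorname{Ric})V=Q\qquad\text{in }M,\\
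g^T=\gamma,\quad W^T=0,\quad V=0,\quad \ell(g)=\rho,\quad \partial_t\rho=B+2\langle\nabla_\nu V,\nu\rangle\qquad\text{on }\Sigma.
\end{gathered}\tag{3.4}$$
The last equation is a dynamic boundary condition. The spaces we use for it are those suggested by Denk, Prüss and Zacher [DPZ].

Put $\bar\rho=\ell(\bar g)+t\,[B(\bar g)-\partial_t\ell(\bar g)]_{t=0}$. Write $g=\bar g+h$ and $\rho=\bar\rho+r$, with
$$z=(h,V,r)\in\mathbb X=\mathbb E\times\mathbb E\times\{r\in\mathbb F^2:\partial_tr\in\mathbb F^1\}.$$

**Lemma 3.** *A family of metrics $g\in\bar g+\mathbb E$ solves (3.1) if and only if it is part of a solution $z\in\mathbb X$ of (3.4).*

*Proof.* Let $\xi$ be a smooth one-form with $\xi^T=0$. Put $J=d\mu_0/d\mu_g$, where the subscript $0$ refers to $g_0$. On $\Sigma$ we have $J\xi(\nu)\,dA_g=e^{-\ell}\xi(\nu_0)\,dA_0$. For smooth $g$, equations (3.2) and (3.3) give
$$\frac d{dt}\int\xi(W)\,d\mu_0+\int\big\langle\widehat E+\widehat{\mathcal L_Wg},\nabla(J\xi)\big\rangle d\mu_g-\int\xi(Q)\,d\mu_0
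=-\frac12\int_\Sigma(\partial_te^{-\ell}+Be^{-\ell})\,\xi(\nu_0)\,dA_0 .\tag{3.5}$$
Any $g\in\bar g+\mathbb E$ with $g^T=\gamma$ is a $W^{2,1}_p$ limit of smooth families with the same induced metric. Along such a sequence $g$ and $\bar\nabla g$ converge uniformly, while $E$, $Q$ and $\nabla W$ converge in $L_p$. So (3.5) holds for $g$, in the sense of distributions in $t$.

Suppose (3.4) holds, and put $Z=W-V$. Integrate the equation for $V$ by parts and subtract it from (3.5). The boundary terms cancel by the last equation of (3.4), leaving
$$\frac d{dt}\int\xi(Z)\,d\mu_0+\int\big\langle\widehat{\mathcal L_Zg},\nabla(J\xi)\big\rangle d\mu_g=0.\tag{3.6}$$
The field $Z$ is continuous, lies in $L_p(W^{1,p})$, vanishes at $t=0$, and is normal along $\Sigma$.

Let $\mathcal V$ be the space of $W^{1,2}$ one-forms with $\xi^T=0$. By (3.6), $\partial_tZ\in L_2(\mathcal V^*)$. Also $\xi(t):=J^{-1}Z^\flat$ lies in $L_2(\mathcal V)$. Pair $(Z(t+\epsilon)-Z(t))/\epsilon$ with $\xi(t+\epsilon)+\xi(t)$, integrate in $t$, and let $\epsilon\to0$. The symmetric matrix $Jg^{-1}$ relating $Z$ to $\xi$ has time derivative in $L_p$, so we obtain
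$$\frac12\frac d{dt}\int|Z|^2+\int\big\langle\widehat{\mathcal L_Zg},\nabla Z\big\rangle\le C\int|\partial_tg||Z|^2 .$$
Since $Z$ is normal along $\Sigma$, integration by parts and approximation give
$$\int\big\langle\widehat{\mathcal L_Zg},\nabla Z\big\rangle=\int\big(|\nabla Z|^2-\operatorname{Ric}(Z,Z)\big)-\int_\Sigma H|Z|^2 .$$
The boundary term is absorbed by the trace inequality, because $H$ is bounded. For $F=|\operatorname{Ric}|+|\partial_tg|$, the Sobolev inequality gives
$$\int F|Z|^2\le\epsilon\|\nabla Z\|_2^2+C_\epsilon(1+\|F(t)\|_p^p)\|Z\|_2^2 .$$
As $\|F(t)\|_p^p$ is integrable in time, Gronwall's inequality yields $Z=0$. Thus $W|_\Sigma=0$.

Conversely, suppose (3.1) holds. Let $V\in\mathbb E$ solve the linear Dirichlet problem for $V$ in (3.4). It is solvable because its principal part is scalar with continuous coefficients, its first-order coefficients are bounded, and its potential is in $L_p$. Now (3.6) holds for $\xi$ vanishing on $\Sigma$, and $Z$ vanishes on $\Sigma$. The same argument gives $V=W$.

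Comparing (3.5) with the equation for $V$ then shows that $\partial_t\ell=B+2\langle\nabla_\nu V,\nu\rangle$. Hence $r=\ell(g)-\bar\rho$ has $\partial_tr\in\mathbb F^1$, and (3.4) holds. ∎

### 3.2. Solving the system

The seven equations in (3.4) define a map
$$\mathcal N:\mathbb X\to L_p\times L_p\times\mathbb F^2\times\mathbb F^1\times\mathbb F^2\times\mathbb F^2\times\mathbb F^1$$
near $0$. The components of $\mathcal N(0)$ are smooth for $t\ge0$. The boundary components vanish at $t=0$, by the choice of $\bar\rho$. Thus $\|\mathcal N(0)\|\to0$ as $T\to0$.

The interior equations are affine in the time derivatives and second space derivatives of $(h,V)$. Their coefficients, and the nonlinear boundary terms, are analytic in $(h,V)$ and their first space derivatives. So (N1) follows from (F1) and (F2). The same reasoning gives (N3); the extra term $X_br$ lies in $\mathbb F^1$ because $r\in\mathbb F^2$. Property (N4) is the usual form of the Ricci–DeTurck equation.

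It remains to prove (N2). Freeze the principal part of $D\mathcal N(0)$ at a boundary point at $t=0$, in Fermi coordinates for $g_0$. We obtain the heat operator on each component of $h$ and $V$. With $u_b=h_{xb}$, the boundary operators are
$$h_{ab},\qquad \partial_xu_b+\partial_ah_{ab}-\tfrac12\partial_b(h_{aa}+h_{xx}),\qquad V,\qquad h_{xx}-r,$$
$$\partial_tr+2\Pi^{ab}\partial_xh_{ab}-4\Pi^{ab}\partial_au_b-2\partial_xV^x .\tag{3.7}$$

Given data, first solve for $V$ and $h_{ab}$ by (F3). The condition on $u$ becomes $\partial_xu=\frac12\nabla_yr$ plus a known element of $\mathbb F^1$. Subtract the solution of the Neumann problem with the known data. What remains of $u$ has transform $i\zeta\,r\,e^{\sigma x}/(2\sigma)$. The last equation becomes
$$m(s,\zeta)\,r=d,\qquad m=s+\frac{2\Pi(\zeta,\zeta)}\sigma,\tag{3.8}$$
with $d\in\mathbb F^1$ known.

We have $|\arg s|<\pi/2$ and $|\arg\sigma|<\pi/4$. Since $\Pi>0$, the two terms of $m$ make an angle of at most $3\pi/4$. Using $|\sigma|\ge1$, we get
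$$|m|\ge c\Big(|s|+\frac{|\zeta|^2}{|\sigma|}\Big)\ge c|\sigma| .$$
If $D$ is a product of the operators $\tau\partial_\tau$ and $\zeta_a\partial_{\zeta_a}$, then $|D\sigma^{\pm1}|\le C|\sigma|^{\pm1}$, and hence $|Dm|\le C|m|$. So $s/m$ and $\sigma/m$ are admissible.

The symbol $1/\sigma$ is the Neumann-to-Dirichlet map, which takes $\mathbb F^1$ to $\mathbb F^2$ by (F3). Thus (3.8) has a solution with $r\in\mathbb F^2$ and $\partial_tr\in\mathbb F^1$, and it is unique by causality. Finally, solve the Dirichlet problem for $h_{xx}$. The model operator is therefore invertible, uniformly in $T$.

Now replace each principal coefficient $c$ of $D\mathcal N(0)$ by $c(0)+\chi(\cdot/\delta)(c-c(0))$, where $\chi$ is a spatial cutoff and $c(0)$ is the frozen value. By (F2), the resulting operator differs from the model by at most $C\delta+C_\delta T^\theta$. It is invertible if first $\delta$ and then $T$ are chosen small. Interior charts are treated in the same way.

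Choose a finite cover by such charts. Lower-order terms and commutators with cutoffs are $O(T^\theta)$ by (F1). Lemma 1 gives (N2).

### 3.3. Conclusion

Lemmas 2 and 3 give a unique solution of (3.1), smooth for $t>0$. Pull it back by the flow of $-W$, based at a positive time. This flow fixes $\Sigma$ pointwise, so the result solves (1.1). This proves (1).

For compatible data, $E(\bar g)$ vanishes to infinite order at $t=0$, and $W(\bar g)=0$. By (3.2) and (3.3), all of $\mathcal N(0)$ vanishes to infinite order. So the solution is smooth up to $t=0$, and we can base the flow of $-W$ there.

Let $g_1,g_2$ be smooth solutions with the same data, and take $\bar g=g_1$. As in [G, §5.1], solve the harmonic map heat flow $\phi_t:(M,g_2(t))\to(M,g_1(t))$ with $\phi=\mathrm{id}$ on $\Sigma$ and at $t=0$, after extending the target past its boundary. The tension field vanishes at $t=0$, so the first compatibility condition holds. For a short time there is therefore a $C^{3+\alpha,(3+\alpha)/2}$ solution, consisting of diffeomorphisms of $M$.

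The metric $(\phi_t)_*g_2$ satisfies $\partial_t\phi=-W\circ\phi$ and solves (3.1). By uniqueness it equals $g_1$. Hence $W=0$, $\phi_t=\mathrm{id}$ and $g_2=g_1$. We can restart this argument as long as $\Pi>0$. This proves (2).

For (3), let $\bar g$ be $g$ plus a fixed linear extension of $\tilde g^T-g^T$ to $M$. The flows $g$ and $\tilde g$ have the same Taylor series at $t=0$, so $\bar g$ is a compatible reference for $\tilde g$. The associated map $\mathcal N$ is $C^1$-close to the one for the reference $g$, uniformly in $T'$, and $\|\mathcal N(0)\|\le C\|\tilde g^T-g^T\|_{C^4}$.

Lemma 2 gives a solution on $[0,T']$ whose spatial $C^1$ distance from $g$ obeys a bound of the same form. It has $\Pi>0$, so by (2) its associated Ricci flow is $\tilde g$. Diffeomorphisms fixing $\Sigma$ do not change $H$, and (3) follows. ∎

## 4. Proof of Theorem B

Take $\bar g=g$. The linearizations of $E$ and $W$ are then $(\partial_t-\Delta_L)h$ and $\beta(h)$.

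We use the following result. Gianniotis [G, §3] proved that $\partial_t-\Delta_L$, with the boundary operators
$$\beta(h),\qquad H'(h),\qquad\text{the trace-free part of }h^T,\tag{4.1}$$
satisfies the complementing condition. By Solonnikov's theory [So], it is an isomorphism between parabolic Hölder spaces, of any high noninteger order, of sections vanishing for $t\le0$. In particular, there is $l=l(k)$ such that the $C^k$ norm of a solution is bounded by the $C^l$ norm of its data, uniformly on short time intervals.

**Step 1: a formal growing solution.** Use Fermi coordinates for $g(0)$ at a point where $\Pi$ has a negative direction. With $\Pi$ evaluated there, put
$$a(\zeta)=-2\Pi(\zeta,\zeta)/|\zeta| .$$
Let $N=l+1$. Choose a small ball $O\Subset\mathbb R^n\setminus\{0\}$ such that $a_+:=\sup_Oa>0$ and $a\ge(1-\frac1{2N})a_+$ on $O$. Let $\mathcal A$ be the span of the functions
$$x^jt^{j'}\int c(\zeta)\,e^{i\zeta\cdot y+|\zeta|x+a(\zeta)t}\,d\zeta,\qquad j,j'\ge0,\quad c\in C_c^\infty(O).$$

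This space is preserved by differentiation and by multiplication by polynomials. Its elements decay rapidly in $(x,y)$, with bounds of the form $(1+t)^Ce^{a_+t}$. Solving ordinary differential equations shows two further facts. The inhomogeneous Dirichlet and Neumann problems for the Euclidean Laplacian are uniquely solvable in $\mathcal A$. The operator $\partial_t-a(D)$ is surjective on boundary values of $\mathcal A$.

Consider the linearization of (3.4) with fixed $\gamma$:
$$\begin{gathered}
(\partial_t-\Delta_L)h=0,\qquad(\partial_t-\Delta-\operatorname{Ric})V=Q'h\qquad\text{in }M,\\
h^T=0,\quad\beta(h)^T=0,\quad V=0,\quad \partial_t\big(h(\nu,\nu)\big)+4\langle\Pi,A'(h)\rangle=2\langle\nabla_\nu V,\nu\rangle\qquad\text{on }\Sigma.
\end{gathered}$$
Here $Q'$ is a first-order spatial operator. Replace $(x,y,t)$ by $\varepsilon(x,y,t)$, expand the coefficients in Taylor series, and seek $h=\sum\varepsilon^jh_j$ and $V=\sum\varepsilon^jV_j$ with components in $\mathcal A$.

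At each order the interior equations are Poisson equations, with right sides determined by earlier terms. The boundary operators are those in (3.7). The elimination of §3.2, with $|\zeta|$ in place of $\sigma$, leaves an equation $(\partial_t-a(D))r_j=\text{known}$. So every order can be solved.

At order zero, take $V_0=0$ and $(h_0)_{ab}=0$. Let $(h_0)_{xx}$ and $(h_0)_{xb}$ have amplitudes $c(\zeta)$ and $i\zeta_bc(\zeta)/(2|\zeta|)$, where $c\ge0$ and $c\not\equiv0$.

The linearizations of (3.2) and (3.3) are identities between differential operators, so they apply to formal series. They show that $Z=\beta(h)-V$ satisfies
$$(\partial_t-\Delta-\operatorname{Ric})Z=0,\qquad Z^T=0,\qquad\widehat{\mathcal L_Zg}(\nu,\nu)=0 .$$
A lowest nonzero coefficient of $Z$ would be harmonic, with zero Dirichlet data for its tangential components and zero Neumann data for its normal component. This is impossible in $\mathcal A$. Hence $Z=0$, and $\beta(h)|_\Sigma=0$ formally.

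**Step 2: an exact linear solution.** Truncate the series after order $N+2$ and take its real part. Return to the original variables. Multiply by a fixed spatial cutoff, and by a cutoff in $t/\varepsilon$ that vanishes for $t\le\varepsilon/2$ and equals $1$ for $t\ge\varepsilon$. Call the result $h^\varepsilon$, and consider it up to the time
$$T_\varepsilon=N a_+^{-1}\,\varepsilon\log(1/\varepsilon).$$

On this interval $e^{a_+t/\varepsilon}\le\varepsilon^{-N}$. The truncation errors are therefore $O(\varepsilon^{-l})$ in $C^l$. The spatial cutoff contributes $O(\varepsilon^\infty)$. The time cutoff acts only where $t\le\varepsilon$, and contributes $O(\varepsilon^{-l-1})$. Thus $(h^\varepsilon)^T=0$ and
$$\|(\partial_t-\Delta_L)h^\varepsilon\|_{C^l}+\|\beta(h^\varepsilon)|_\Sigma\|_{C^l}\le C\varepsilon^{-N}.$$
At the origin, at time $T_\varepsilon$, formula (2.1) gives
$$H'(h^\varepsilon)=\frac1{2\varepsilon}\int|\zeta|\,c(\zeta)\,e^{a(\zeta)T_\varepsilon/\varepsilon}d\zeta+O\big(\varepsilon^{-N}|\log\varepsilon|^C\big)\ge c_1\varepsilon^{-N-1/2},\qquad c_1>0.$$

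Remove the two errors by solving problem (4.1), with zero data for its last two boundary operators. We obtain a smooth $h$, vanishing near $t=0$, such that
$$(\partial_t-\Delta_L)h=0,\quad\beta(h)|_\Sigma=0,\quad\|h^T\|_{C^k}\le C\varepsilon^{-N},\quad\sup|H'(h)|\ge c_1\varepsilon^{-N-1/2}.$$
Fix $\varepsilon$ so small that $T'=T_\varepsilon\le\min(\delta,T)$ and $\|h^T\|_{C^k}<\frac\delta2\sup|H'(h)|$.

**Step 3: Ricci flows.** For small $\kappa$, solve the Ricci–DeTurck equation on $[0,T']$ with initial value $g(0)$ and boundary conditions
$$W=0,\qquad H(g_\kappa)=H(g)+\kappa H'(h),\qquad[g_\kappa^T]=[(g+\kappa h)^T].$$
Its linearization is (4.1). The implicit function theorem gives $g_\kappa=g+\kappa h+O(\kappa^2)$ in $C^{k+2}$. The solution is smooth by [G, Theorem 1.1], since the data agree with those of $g$ near $t=0$.

Pull $g_\kappa$ back by the flow of $-W$, based at $t=0$. This gives a Ricci flow $\tilde g=g+O(\kappa)$ in $C^k$, with the same induced metric and mean curvature as $g_\kappa$. For small $\kappa\ne0$ it has the required properties. ∎

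## 5. Proof of Theorem C

Choose a reference $\bar g$, for instance $\bar g\equiv g_0$. Put $Y=-\nabla^{\bar g}f(\bar g)$ and $U=W+Y+\nabla f(g)$. The problem in DeTurck gauge is
$$\partial_tg=-2\operatorname{Ric}+\mathcal L_{W+Y}g,\qquad g^T=g_0^T,\qquad U|_\Sigma=0.\tag{5.1}$$
The first equation is the same as $\partial_tg=-2(\operatorname{Ric}+\nabla^2f)+\mathcal L_Ug$. By (1.2), problem (5.1) reads $\mathcal N(h)=0$, where $g=\bar g+h$ and
$$\mathcal N(h)=\Big(\partial_tg+2\operatorname{Ric}-\mathcal L_{W+Y}g,\ \ h^T,\ \ \langle W+Y,\nu\rangle+H-\eta,\ \ (W+Y)^T+d_\Sigma f(g)\Big).$$
We regard $\mathcal N$ as a map from $\mathbb E$ to $L_p\times\mathbb F^2\times\mathbb F^1\times\mathbb F^1$. The boundary components of $\mathcal N(0)$ vanish, so $\|\mathcal N(0)\|\to0$ as $T\to0$. Only the term $d_\Sigma f$ is nonlocal.

### 5.1. The nonlocal term

Let $\mathbb G=L_p(W^{2,p})\cap W^{1/2}_p(W^{1,p})$, where the outer spaces refer to time and sections again vanish for $t\le0$. Since $p\ge2$, the mixed derivative embedding gives $\mathbb E\subset H_p^{1/2}(W^{1,p})\subset W_p^{1/2}(W^{1,p})$. Thus $\mathbb E\subset\mathbb G$. Also,
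$$\|\nabla q|_\Sigma\|_{\mathbb F^1}\le C\|q\|_{\mathbb G}.\tag{5.2}$$
The spatial part of (5.2) is the usual trace theorem. For the time part, let $v=\nabla q(t)-\nabla q(t-\epsilon^2)$. In a collar,
$$|v(0,y)|\le\epsilon^{-1}\int_{-\epsilon}^0|v|\,dx+\int_{-\epsilon}^0|\partial_xv|\,dx .$$
Take $p$-th powers and integrate against $\epsilon^{-p}\,d\epsilon\,dy\,dt$. Hölder's inequality bounds the first term by the $W^{1/2}_p(W^{1,p})$ norm. Hardy's inequality bounds the second by the $L_p(W^{2,p})$ norm. This proves (5.2).

Call a time-independent operator $K$ *smoothing* if it is bounded from $W^{1,p}$ to $W^{2,p}$. Then $h\mapsto\nabla Kh|_\Sigma$ maps $\mathbb E$ boundedly into $W_p^{1/2}(W^{1-1/p,p}(\Sigma))$. Its norm as a map into $\mathbb F^1$ is therefore $O(T^\theta)$.

For a smooth metric, define $q=Ph$ by
$$(\Delta-1)q=\operatorname{div}\operatorname{div}h,\qquad\partial_\nu q=(\operatorname{div}h)(\nu)+\operatorname{div}_\Sigma u.\tag{5.3}$$
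The weak form is
$$\int\big(\langle\nabla q,\nabla\varphi\rangle+q\varphi\big)=\int\langle\operatorname{div}h,\nabla\varphi\rangle+\int_\Sigma\varphi\operatorname{div}_\Sigma u .$$
For $h\in W^{1,p}$ and $\varphi\in W^{1,p'}$, the last term pairs $W^{-1/p,p}(\Sigma)$ with $W^{1/p,p'}(\Sigma)$. By elliptic $L_p$ theory, $P$ is bounded on $W^{1,p}$ and on $W^{2,p}$. Hence it is bounded on $\mathbb G$.

**Lemma 4.** *For small $T$, the map $h\mapsto d_\Sigma\big(f(\bar g+h)-f(\bar g)\big)$ is smooth from a ball in $\mathbb E$ to $\mathbb F^1$, with radius and bounds independent of $T$. It depends smoothly on smooth, possibly time-dependent, variations of $\bar g$ and $\eta$. At $g_0$,*
$$f'(h)=\tfrac12(\operatorname{tr}h-Ph)+Kh\qquad\text{with $K$ smoothing.}$$

*Proof.* Consider the form
$$\int\big(4\langle\nabla w,\nabla\varphi\rangle+Rw\varphi\big)d\mu+2\int_\Sigma(H-\eta)w\varphi\,dA .$$
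The second-order part of $R$ is $\partial_k\big(g^{ij}g^{kl}(\partial_ig_{jl}-\partial_lg_{ij})\big)$. With $\gamma=g^T$, integrating it by parts produces the boundary integrand $\gamma^{ab}\nu^l(\partial_ag_{bl}-\partial_lg_{ab})$. On the other hand, $2H=\gamma^{ab}\nu^l(\partial_lg_{ab}-2\partial_ag_{bl})$. The normal derivatives of $g$ cancel.

The form is thus at most quadratic in first derivatives of $g$ in $M$, and affine in tangential derivatives of $g$ on $\Sigma$. Since $p>n+1$, we have $W^{1,p}\cdot W^{1,p'}\subset W^{1,p'}$ and $L_p\cdot W^{1,p'}\subset L_{p'}$. So the form is bounded on $W^{1,p}\times W^{1,p'}$, and it is analytic in $g\in W^{1,p}$ and in $\eta$.

The lowest eigenvalue of $g_0$ is simple. By the implicit function theorem, $(w,\lambda)\in W^{1,p}\times\mathbb R$ is analytic in $g\in W^{1,p}$ near $g_0$, and in $\eta$. The function $w$ stays positive, so it is the ground state.

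For any Banach space $X$, the space $W^{1/2}_p(X)$ embeds in $L_\infty(X)$. By the Leibniz rule for differences, bounded multilinear maps act on such spaces, also when some factors are instead bounded Lipschitz functions of $t$. Applying this to the power series of $w$ shows that $h\mapsto w(\bar g+h)-w(\bar g)$ is analytic into $W^{1/2}_p(W^{1,p})$.

Next, uniqueness of weak solutions shows that, for almost every $t$, $w$ is the $W^{2,p}$ solution of
$$(1-4\Delta_g)w=(1+\lambda-R)w,\qquad2\partial_\nu w=(\eta-H)w .$$
The right sides depend analytically on $h\in\mathbb E$, with values in $L_p$ and $L_p(W^{1-1/p,p})$. The solution operator is analytic in $g\in C^1$. Hence the map is analytic into $\mathbb G$. The first two assertions now follow from (5.2), (F2) and $df=-2\,dw/w$.

Finally, differentiate (1.2) using (2.1). The function $\operatorname{tr}h-2f'$ solves (5.3) up to errors. The interior errors are $\lambda'$ and terms of order at most one in $(h,f')$. The boundary errors have order zero in $h$. Their norms in $L_p$ and $W^{1-1/p,p}$ are at most $C\|h\|_{W^{1,p}}$. The $W^{2,p}$ Neumann estimate gives the last assertion. ∎

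Properties (N1), (N3) and (N4) now follow as in §3.2.

### 5.2. The linear problem

We have $\bar g-g_0\to0$ in $\mathbb E$ as $T\to0$. By (2.1) and Lemma 4, $D\mathcal N(0)$ therefore differs by $o(1)$ from the following operator, formed with $g_0$:
$$Lh=\Big((\partial_t-\Delta)h,\ \ h^T,\ \ \tfrac12(\nabla_\nu h)(\nu,\nu),\ \ (\operatorname{div}h)^T-\tfrac12d_\Sigma Ph\Big).$$

Consider first the Euclidean half-space. Let $L^0$ be $L$ without the term involving $P$. It is invertible by (F3): solve a Dirichlet problem for $h_{ab}$, and then Neumann problems for $h_{xx}$ and $u$. The operator $L(L^0)^{-1}$ leaves the first three components unchanged. So it suffices to invert it on data $(0,0,0,v)$.

For such data, $h_{ab}=h_{xx}=0$, and the transform of $u$ is $\sigma^{-1}ve^{\sigma x}$. Put $\omega=\sqrt{1+|\zeta|^2}$ and $e=i\zeta\cdot v/\sigma$. Problem (5.3) becomes
$$(\partial_x^2-\omega^2)q=2\sigma e\exp(\sigma x),\qquad\partial_xq(0)=2e .$$
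Multiplying by $\exp(\omega x)$ and integrating over $x<0$ gives $q(0)=2e/(\sigma+\omega)$. The operator on $v$ therefore has symbol
$$I+\frac{\zeta\otimes\zeta}{\sigma(\sigma+\omega)},\qquad\text{with inverse}\qquad I-\frac{\zeta\otimes\zeta}{\sigma^2+\sigma\omega+|\zeta|^2}.$$
The three terms in the last denominator lie in one closed quadrant. Its modulus is thus at least $|\sigma|^2$, and the inverse is admissible. So the model operator is invertible, uniformly in $T$.

Problem (5.1) is invariant under parabolic rescaling, with $\eta$ scaled like $H$. After rescaling, every point has a chart in which $g_0$ agrees with a metric $g_j$ on the model space that is Euclidean outside a compact set and $\delta$-close to Euclidean in $C^3$.

The corresponding operator $P_j$ is $O(\delta)$-close to the Euclidean one on $W^{1,p}$ and $W^{2,p}$. By (5.2), $L_j$ is $O(\delta)$-close to the model operator. It is therefore invertible for small $\delta$.

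For a cutoff $\psi_j$, the function $P\psi_jh-\psi_jP_jh$ solves a Neumann problem whose data have order one in $(h,P_jh)$ in the interior and order zero on the boundary. So $P\psi_j-\psi_jP_j$ is smoothing, and likewise $\psi_jP-P_j\psi_j$. Lemma 1 gives (N2).

### 5.3. Conclusion

Lemma 2 gives a unique solution of (5.1). It is smooth for $t>0$, and up to $t=0$ for compatible data. Pulling back by the flow of $-U$, which fixes $\Sigma$, gives a solution of (1.3).

Given smooth solutions $g_1,g_2$ with the same initial value, take $\bar g=g_1$ and solve
$$\partial_t\phi=\Delta_{g_2,g_1}\phi-d\phi\big(\nabla f(g_2)\big)-Y\circ\phi,$$
with $\phi=\mathrm{id}$ on $\Sigma$ and at $t=0$. The right side vanishes at $t=0$. It equals $-U\circ\phi$ for the metric $\phi_*g_2$, which therefore solves (5.1). As in §3.3, we conclude that $g_1=g_2$.

The proof of Lemma 4 shows that $\lambda$ is continuous in $W^{1,p}$, so $\lambda(g(t))\to\lambda(g_0)$.

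For variations $h$ preserving $e^{-f}d\mu$, Lott [Lo, Proposition 2] computed the first variation of the functional with $\eta=0$:
$$-\int_M\langle h,\operatorname{Ric}+\nabla^2f\rangle e^{-f}d\mu-\int_\Sigma\big(\langle h^T,A\rangle+h(\nu,\nu)(H-\partial_\nu f)\big)e^{-f}dA .$$
When $h^T=0$, the $\eta$ term adds $\int_\Sigma\eta\,h(\nu,\nu)e^{-f}dA$. At the minimizer the boundary terms cancel, by (1.2). Hence
$$\lambda'(h)=-\int_M\langle h,\operatorname{Ric}+\nabla^2f\rangle e^{-f}d\mu\qquad\text{if }h^T=0,\tag{5.4}$$
and (1.4) follows. ∎

## 6. Proof of Theorem D

Let $\mathcal N_*$ be the map of §5 for $\bar g\equiv g_*$. Then $\mathcal N_*(0)=0$. Its linearization is the time-independent operator
$$L_*h=\big(\partial_th+2Sh-\mathcal L_{U'h}g_*,\ \ h^T,\ \ U'h|_\Sigma\big).$$
By §5.2 it is invertible on short intervals. Solving successively, it is invertible on every bounded interval.

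**Step 1: no nondecaying modes.** Suppose $L_*(e^{st}h)=0$, with $h\in W^{2,p}$ complex and $\operatorname{Re}s\ge0$. Solve the coercive elliptic problem $\operatorname{div}(e^{-f}\mathcal L_Xg_*)=\operatorname{div}(e^{-f}h)$ with $X|_\Sigma=0$. Then $X\in W^{3,p}$, and $h_0=h-\mathcal L_Xg_*$ satisfies $h_0^T=0$ and $\operatorname{div}(e^{-f}h_0)=0$.

By diffeomorphism invariance, $S(\mathcal L_Xg_*)=0$. Hence
$$sh_0+2Sh_0=\mathcal L_{U'h-sX}\,g_* .$$
Pair this with the conjugate of $h_0$ in $L_2(e^{-f}d\mu)$. The right side contributes zero, because $U'h-sX$ vanishes on $\Sigma$. Taking real parts and using strict stability gives $h_0=0$.

Now $U'h-sX$ is a Killing field vanishing on $\Sigma$, so it is zero. Since $\operatorname{Ric}+\nabla^2f=0$,
$$sX=U'(\mathcal L_Xg_*)=\Delta X+\operatorname{Ric}(X)+[X,\nabla f]=\Delta X-\nabla_{\nabla f}X .$$
Integration by parts gives $X=0$. Thus $h=0$.

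**Step 2: invertibility on the half-line.** Let $\mathcal K$ be the Banach space of $W^{2,1}_p$ solutions of $L_*h=0$ on $[0,1]$, with no initial condition. Let $\chi(t)$ vanish near $0$ and equal $1$ for $t\ge\frac12$. Then $L_*(\chi h)=(\dot\chi h,0,0)$. So $h$ extends uniquely to all $t>0$, and
$$\|h\|_{W^{2,1}_p(M\times[1,2])}\le C\|h\|_{L_p(M\times[0,1])}.$$
Time translations therefore form a continuous semigroup on $\mathcal K$ whose time-one map is compact.

If that map had spectral radius at least $1$, it would have a finite-dimensional eigenspace for an eigenvalue of modulus at least $1$. A common eigenvector of the translations in this space would contradict Step 1. Hence solutions of $L_*h=0$ decay like $e^{-2\kappa t}$, for some $\kappa>0$.

Decompose general data by a partition of unity in time into pieces supported in intervals of length $2$. Solve for each piece, and sum using Young's inequality. This shows that $L_*$ is an isomorphism between the spaces of §5 on $[0,\infty)$ with weight $e^{\kappa t}$.

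**Step 3: the nonlinear flow.** Take $\bar g=g_0+\chi(t)(g_*-g_0)$. The product estimates and the proof of Lemma 4 apply unchanged in the weighted spaces. As $g_0\to g_*$ in $C^4$, the map $\mathcal N$ converges to $\mathcal N_*$ in $C^1$ on a fixed ball, with $D^2\mathcal N$ bounded.

The proof of Lemma 2 now gives a solution on $[0,\infty)$. Its regularity argument applies on the half-line because $\vartheta$ and its derivatives are bounded. So $g-g_*$ decays exponentially in every $C^k$, and so does $U$. The flow of $-U$ therefore converges exponentially in $C^\infty$ to a diffeomorphism $\psi$ fixing $\Sigma$. Since $\bar g=g_0$ near $t=0$, the pulled-back solution continues the one from Theorem C. It converges to $\psi^*g_*$.

**Step 4: convex domains.** For a Euclidean domain with $\eta=H$, the function $f$ is constant and the flat metric is stationary. Let $h^T=0$ and $\operatorname{div}h=0$. Put $\rho=h(\nu,\nu)$ and $q=\operatorname{tr}h-2f'(h)$. By (5.4), $\lambda'(h)=0$. Then (1.2) and (2.1) give
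$$-2Sh=\Delta h+\nabla^2q,\qquad\Delta q=0,\qquad\partial_\nu q=\operatorname{div}_\Sigma u .$$
On $\Sigma$, the equation $\operatorname{div}h=0$ reads
$$(\nabla_\nu h)(\nu,\nu)=-\operatorname{div}_\Sigma u-H\rho,\qquad(\nabla_\nu h)(\nu,\cdot)^T=-Hu-A(u,\cdot).$$
Integrating by parts, we find
$$\int\langle\Delta h,h\rangle=-\int|\nabla h|^2-\int_\Sigma\big(\rho\operatorname{div}_\Sigma u+H\rho^2+2H|u|^2+2A(u,u)\big),$$
$$\int\langle\nabla^2q,h\rangle=\int_\Sigma h(\nu,\nabla q)=\int_\Sigma\rho\operatorname{div}_\Sigma u-\int|\nabla q|^2 .$$
The terms $\rho\operatorname{div}_\Sigma u$ cancel, and
$$2\int\langle Sh,h\rangle=\int\big(|\nabla h|^2+|\nabla q|^2\big)+\int_\Sigma\big(H\rho^2+2H|u|^2+2A(u,u)\big).$$
If $A\ge0$, the right side is nonnegative and can vanish only for constant $h$. Every vector of $\mathbb R^{n+1}$ is tangent to $\Sigma$ somewhere, so a constant $h$ with $h^T=0$ is zero. The domain is strictly stable. ∎
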